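# Hopf algebras of polynomial growth: a non-noetherian example, faithful flatness, and Frobenius quotient rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brown and Gilmartin asked whether every finitely generated Hopf algebra of finite Gelfand–Kirillov dimension is noetherian. We show that the answer is no. Our example has GK-dimension 3, is cosemisimple over ℂ, and contains an element with only a one-sided inverse. We then show that, in the absence of one-sided inverses, the Nichols–Zoeller and Larson–Sweedler theorems have infinite-dimensional forms. A weakly finite Hopf algebra is faithfully flat over every Hopf subalgebra of subexponential growth. A noetherian Hopf algebra of subexponential growth has a quasi-Frobenius ring of fractions.

## 1. Introduction

Bottegoni, Ferri and Saracco [BFS] relate one-sided antipodes to the Frobenius property of the free Hopf module functor. Their examples, like those of Green, Nichols and Taft [GNT], come from free constructions. At the opposite extreme, a finite-dimensional Hopf algebra has three basic properties:

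1. one-sided inverses are two-sided;
2. it is free over its Hopf subalgebras [NZ];
3. it is a Frobenius algebra [LS].

We ask what survives when finite dimension is relaxed to polynomial growth. The first property can fail. Whenever it holds for matrices, natural versions of the other two hold as well.

We work over a field $k$. *Affine* means finitely generated as an algebra, and *noetherian* means left and right noetherian.

An algebra $R$ is *weakly finite* if $\alpha\beta=1$ implies $\beta\alpha=1$ in every $M_n(R)$. Equivalently, every surjection between free modules of the same finite rank is bijective. Noetherian algebras, PI algebras, residually finite-dimensional algebras and Ore domains are weakly finite.

An algebra $A$ is *left amenable* if, for every finite-dimensional subspace $C\ni1$ and every $\eta>0$, there is a finite-dimensional subspace $F$ with
$$\dim CF<(1+\eta)\dim F .$$
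Right amenability uses $FC$. If all affine subalgebras of $A$ have subexponential growth, then $A$ is amenable on both sides: take $F$ to be a suitable power of $C$. This covers algebras of finite GK-dimension and PI algebras.

### Results

**Theorem A.** *Suppose $k$ contains an element $s$ with $s^2+s=1$. There is an affine Hopf algebra $L$ with bijective antipode and $\operatorname{GKdim}L=3$ which contains elements $T,T^*$ with $T^*T=1\neq TT^*$. It is neither left nor right noetherian. For $k=\mathbb C$ and $s>0$, it is the Hopf $*$-algebra of a compact quantum group, and hence cosemisimple.*

*Over every field there is an affine non-noetherian Hopf algebra of GK-dimension at most $6$.*

**Theorem B.** *Let $H$ be a weakly finite Hopf algebra.*

1. *Suppose the antipode of $H$ is bijective. If $A\subseteq H$ is a left (right) amenable right coideal subalgebra, then $H$ is flat as a left (right) $A$-module.*
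2. *If $K\subseteq H$ is a left or right amenable Hopf subalgebra, then $K$ has bijective antipode, and $H$ is a projective generator as a left and as a right $K$-module. In particular $H$ is faithfully flat over $K$.*

**Theorem C.** *Let $A$ be a noetherian, left and right amenable, right coideal subalgebra of a weakly finite Hopf algebra. Then $A$ has a quasi-Frobenius classical ring of fractions. If $A$ has finite global dimension, it is semiprime.*

**Corollary D.** *Let $H$ be a noetherian Hopf algebra of finite GK-dimension. Then $H$ is flat over all its right coideal subalgebras and faithfully flat over all its Hopf subalgebras. All its Hopf subalgebras are therefore noetherian. Moreover $H$ has a quasi-Frobenius ring of fractions, and is semiprime if it has finite global dimension.*

*The two flatness statements also hold for every PI Hopf algebra and every Hopf domain of finite GK-dimension.*

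Indeed, all these Hopf algebras are weakly finite, and all their subalgebras are amenable. Theorem B(2) with $K=H$ gives bijectivity of the antipode, so Theorems B(1) and C apply.

### Previous results

**Affine versus noetherian.** Theorem A answers [BG, Question G]. The answer is positive for commutative Hopf algebras and, over algebraically closed fields of characteristic zero, for cocommutative and for connected ones; see [BG]. Huang, Tang, Wang and Zhang [HTWZ] recently proved the converse implication: noetherian Hopf algebras of finite GK-dimension are affine. They use Sciandra's theorem [Sc] that noetherian Hopf algebras have bijective antipode, and they pose Question G again in [HTWZ, §4.2].

**Flatness.** Montgomery [Mo, Question 3.5.4] asked whether Hopf algebras are faithfully flat over their Hopf subalgebras. This fails in general [Sch], even over finite-dimensional Hopf subalgebras [Sk5]. It was known in the following main cases:

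- $H$ is commutative, pointed, finite-dimensional or cosemisimple (see [NZ], [Ch] and the references in [Ch]);
- $H$ is weakly finite and $K$ is finite-dimensional [Sk2] or commutative [Sk5];
- $H$ is noetherian and residually finite-dimensional, and $K$ is noetherian [Sk3];
- $H$ is noetherian and PI [Sk4, HTWZ].

Theorem B(2) makes no assumption of commutativity, polynomial identity or residual finiteness, and imposes no chain condition on $K$.

**Rings of fractions.** Theorem C is a generic form of the Brown–Goodearl conjecture that noetherian Hopf algebras are Gorenstein. That conjecture is known for PI Hopf algebras [WZ, HTWZ]. Artinian rings of fractions were obtained in [Sk3] under residual finite-dimensionality. The semiprimeness question is from [BGo, §1.9].

The preprint [GKH] concerns GK-homogeneity, a standard route to artinian rings of fractions in finite GK-dimension. I have not seen its text, and it may overlap with that case of Theorem C.

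I do not prove the Brown–Goodearl conjecture itself, and Theorem A leaves Question G open for domains.

## 2. The example

Fix $s\in k$ with $s^2+s=1$.

### 2.1 The algebra

Let $L$ be generated by idempotents $a,b$ with $a+b=1$ and by elements
$$x,x^*\in aLa,\qquad y\in aLb,\qquad y^*\in bLa,\qquad z,z^*\in bLb,$$
subject to
$$x^*x=a,\quad y^*y=b,\quad x^*y=y^*x=0,\quad xx^*+yy^*=a,\quad zz^*=z^*z=b. \tag{2.1}$$
The stars are only labels. This is the Leavitt path algebra of the graph with two vertices, a loop at each, and one edge between them.

Put $p_0=p_0^*=b$, and put $p_i=x^{i-1}y$ and $p_i^*=y^*(x^*)^{i-1}$ for $i\ge1$. Write $z^0=b$ and $z^{-l}=(z^*)^l$.

**Lemma 2.1.** *The elements*
$$a,\qquad x^m,\ (x^*)^m\quad(m\ge1),\qquad p_iz^lp_j^*\quad(i,j\ge0,\ l\in\mathbb Z)$$
*form a basis of $L$. The algebra $L$ has GK-dimension $3$, is not weakly finite, and is noetherian on neither side.*

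*Proof.* Give these elements the weights $0$, $m$ and $i+|l|+j$ respectively. By (2.1), left multiplication by a generator preserves their span and raises weight by at most one. The only product that is neither zero nor a listed element is
$$x(x^*)^m=a(x^*)^{m-1}-p_1p_m^* .$$
The span contains $1$, so it is $L$.

For independence, let $L$ act on the free $k[t^{\pm1}]$-module with basis $v_0,v_1,\dots$. Let $b$ be the projection onto $v_0$, and set
$$yv_0=v_1,\quad y^*v_1=v_0,\quad zv_0=tv_0,\quad z^*v_0=t^{-1}v_0,$$
$$xv_i=v_{i+1},\quad x^*v_{i+1}=v_i\qquad(i\ge1),$$
with all other values of these six operators zero. The relations hold. The element $p_iz^lp_j^*$ acts as $t^l$ times the matrix unit $E_{ij}$. The remaining elements act as distinct shifts on $v_i$ for large $i$. So the elements are independent.

A basis element of weight $n\geq1$ is a product of $n$ generators, and the number of basis elements of weight at most $n$ grows like $n^3$. Hence $\operatorname{GKdim}L=3$.

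For $T=x+y$ and $T^*=x^*+y^*$ we have $T^*T=1$ and $TT^*=a\ne1$. Since $p_i^*p_j=\delta_{ij}b$, the infinite sums $\sum p_iL$ and $\sum Lp_i^*$ are direct. ∎

### 2.2 The coproduct

We realise $L$ as the universal algebra coacting on a five-dimensional algebra, in the manner of Wang's quantum automorphism groups [Wa].

Let $B=M_2(k)\times k$, with ordered basis $e_{11},e_{12},e_{21},e_{22},f$. Define a linear form $\psi$ by
$$\psi(e_{11})=1,\qquad\psi(e_{22})=s,\qquad\psi(f)=s^2,\qquad\psi(e_{12})=\psi(e_{21})=0 .$$
Let $D\subset B$ be the subalgebra spanned by $e_{11}$ and $e_{22}+f$. For an algebra $R$, let $\Phi(R)$ be the set of unital algebra maps $\rho\colon B\to B\otimes R$ satisfying
$$\rho(D)\subseteq D\otimes R,\qquad(\psi\otimes\mathrm{id})\rho(\xi)=\psi(\xi)1\quad(\xi\in B).$$

**Proposition 2.2.** *The functor $\Phi$ is represented by $L$.*

*Proof.* A unital algebra map from $B$ to an algebra $R'$ amounts to an idempotent $\pi$ together with elements $w\in(1-\pi)R'\pi$ and $w'\in\pi R'(1-\pi)$ such that $w'w=\pi$. These are the images of $e_{11},e_{21},e_{12}$, and the image of $e_{22}$ is $ww'$.

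Write $\rho=(\rho_1,\rho_0)$ with $\rho_1\colon B\to M_2(R)$ and $\rho_0\colon B\to R$. Invariance of $\psi$ reads
$$\rho_1(\xi)_{11}+s\,\rho_1(\xi)_{22}+s^2\rho_0(\xi)=\psi(\xi)1. \tag{2.2}$$
This is automatic for $\xi=1$, so it need only be imposed on the four $e_{ij}$.

*The element $e_{11}$.* The condition on $D$ says that $\rho_1(e_{11})=\operatorname{diag}(a,b)$ and $\rho_0(e_{11})=b$ for some idempotents $a,b$. Equation (2.2) then says $a+b=1$.

So $\rho_0$ is given by $y\in aRb$ and $y^*\in bRa$ with $y^*y=b$. The map $\rho_1$ is given by
$$w\in\begin{pmatrix}bRa&bRb\\ aRa&aRb\end{pmatrix},\qquad w'\in\begin{pmatrix}aRb&aRa\\ bRb&bRa\end{pmatrix},\qquad w'w=\operatorname{diag}(a,b).$$

*The elements $e_{21}$ and $e_{12}$.* Equation (2.2) says
$$w_{11}+sw_{22}+s^2y=0,\qquad w'_{11}+sw'_{22}+s^2y^*=0 .$$
Separate the components in $aRb$ and $bRa$. These equations then say exactly that
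$$w=\begin{pmatrix}0&sz^*\\ x&-sy\end{pmatrix},\qquad w'=\begin{pmatrix}0&x^*\\ z&-sy^*\end{pmatrix}$$
for some $x,x^*\in aRa$ and $z,z^*\in bRb$. We compute
$$w'w=\begin{pmatrix}x^*x&-sx^*y\\ -sy^*x&szz^*+s^2b\end{pmatrix},\qquad ww'=\begin{pmatrix}sz^*z&-s^2z^*y^*\\ -syz&xx^*+s^2yy^*\end{pmatrix}.$$
Since $1-s^2=s$, the equation $w'w=\operatorname{diag}(a,b)$ is equivalent to
$$x^*x=a,\qquad x^*y=y^*x=0,\qquad zz^*=b .$$

*The element $e_{22}$.* Since $s^3+s^2=s$, equation (2.2) says $z^*z+xx^*+yy^*=1$. This is equivalent to $z^*z=b$ and $xx^*+yy^*=a$.

We have obtained exactly the defining relations of $L$, and every step is reversible. ∎

Number the basis of $B$ as $\xi_1,\dots,\xi_5$, and write the universal map as $\rho(\xi_j)=\sum_i\xi_i\otimes u_{ij}$. Then
$$u=\begin{pmatrix}
a&0&0&sb&s^2b\\
0&x^*&sz^*&-s^2z^*y^*&s^2z^*y^*\\
0&z&x&-syz&syz\\
b&-sy^*&-sy&xx^*+s^2yy^*&syy^*\\
b&y^*&y&yy^*&xx^*
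\end{pmatrix}.$$

Clearly $(\rho\otimes\mathrm{id})\rho\in\Phi(L\otimes L)$ and $\mathrm{id}_B\in\Phi(k)$. By Proposition 2.2 there are algebra maps $\Delta$ and $\varepsilon$ with
$$\Delta(u_{ij})=\sum_l u_{il}\otimes u_{lj},\qquad\varepsilon(u_{ij})=\delta_{ij}.$$
The $u_{ij}$ generate $L$, so $L$ is a bialgebra. For example,
$$\begin{aligned}
\Delta(a)&=a\otimes a+b\otimes b,\\
\Delta(x)&=x\otimes x+s\,z\otimes z^*+yz\otimes y,\\
\Delta(y)&=y\otimes x+s\,y^*\otimes z^*+(xx^*-s\,yy^*)\otimes y,\\
\Delta(z)&=z\otimes x^*+x\otimes z+yz\otimes y^*.
\end{aligned}$$

### 2.3 The antipode

The relations of $L$ show that there is an algebra anti-homomorphism $S$ which fixes $a$ and $b$, interchanges $x$ and $x^*$, and satisfies
$$S(y)=z^*y^*,\qquad S(y^*)=yz,\qquad S(z)=sz,\qquad S(z^*)=s^{-1}z^* .$$
It fixes $xx^*$ and $yy^*$, and we have $S(yz)=sy^*$ and $S(z^*y^*)=s^{-1}y$. Its square rescales the generators, so $S$ is bijective.

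Let $(g_1,\dots,g_5)=(1,s,1,s,s^2)$, and let $i\mapsto i'$ be the transposition of $2$ and $3$. Inspection of $u$ gives
$$S(u_{ij})=\frac{g_j}{g_i}\,u_{j'i'} .$$
In terms of the invertible matrix $G_{ij}=\psi(\xi_i\xi_j)$, this says $S(u)=G^{-1}u^{\mathsf T}G$.

Since $\rho$ is multiplicative and preserves $\psi$, we have $u^{\mathsf T}Gu=G$. Hence $S(u)u=1$. Applying $S$ entrywise to $u^{\mathsf T}Gu=G$ gives
$$S(u)^{\mathsf T}G^{\mathsf T}S(u)=G^{\mathsf T},$$
so $S(u)$ also has a left inverse. Therefore $S(u)=u^{-1}$.

The antipode axioms thus hold on a generating subcoalgebra. As $S$ is an anti-homomorphism, they hold on all of $L$.

### 2.4 End of the proof of Theorem A

Let $k=\mathbb C$ and $s>0$. Define an antilinear involution on $L$ by
$$a^\dagger=a,\qquad x^\dagger=x^*,\qquad y^\dagger=y^*,\qquad z^\dagger=sz^* .$$
Then $w^\dagger=w'$. So $\rho$ is a $*$-homomorphism, and hence so is $\Delta$.

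Choose a basis of $B$ that is orthonormal for the inner product $\psi(\xi^\dagger\xi')$. In this basis the matrix of $\rho$ is an invertible isometry, hence unitary. A Hopf $*$-algebra generated by the entries of a unitary corepresentation is the algebra of a compact quantum group, and is cosemisimple [DK].

Finally, suppose $t^2+t-1$ has no root in $k$. Then $\operatorname{char}k\ne5$, so its roots $s,s'$ generate a quadratic Galois extension $k'$. Conjugating scalars and exchanging the factors gives a semilinear Hopf involution of $L_s\otimes_{k'}L_{s'}$. Its fixed points form a Hopf $k$-algebra $L_0$ with $L_0\otimes k'\cong L_s\otimes_{k'}L_{s'}$. So $L_0$ is affine, has GK-dimension $6$, and is not noetherian. ∎

**Remark** (not used in the proofs). The C\*-envelope of $L$ is the graph C\*-algebra that Hong and Szymański [HS] identify with $C(SU_q(2))$. The construction was suggested by the free composition, in the sense of Bisch and Jones [BJ], of inclusions of indices $2$ and $(3+\sqrt5)/2$. Polynomial growth reflects the fact that
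$$\begin{pmatrix}1&1\\1&0\end{pmatrix}\begin{pmatrix}0&1\\1&0\end{pmatrix}$$
is unipotent.

## 3. Dimension inequalities in weakly finite Hopf algebras

In this section $H$ is a weakly finite Hopf algebra with bijective antipode $S$. Then so is $H^{\mathrm{op}}$. Comodules are right comodules, and *coideal* means right coideal. We omit summation signs in Sweedler notation. From now on $X^n$ denotes a direct sum.

A nonzero coideal $V$ satisfies
$$\varepsilon(V)\ne0,\qquad VH=H=HV. \tag{3.1}$$
This follows from $v=\varepsilon(v_1)v_2$ and $v_1S(v_2)=\varepsilon(v)1=S^{-1}(v_2)v_1$.

We need one result from linear algebra.

**Noncommutative rank theorem** ([FR]; in this form [IQS, Theorem 1.5]). *Let $X,Y$ be finite-dimensional vector spaces, let $\mathcal S\subseteq\operatorname{Hom}(X,Y)$ be a subspace, and put*
$$c=\max_{U\subseteq X}\,(\dim U-\dim\mathcal SU).$$
*Then for some $N\geq1$ there is $g\in\mathcal S\otimes M_N(k)$ such that $g\colon X^N\to Y^N$ has kernel of dimension $Nc$.*

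The theorem is usually stated for square matrices over a sufficiently large field. For rectangular matrices, pad with zeros. For a small finite field, find $g$ over a finite extension and embed that extension in a matrix algebra over $k$. The number $c$ does not change, because the largest maximizing subspace is unique and hence Galois stable.

The next lemma is the main tool. The idea of applying weak finiteness to a well-chosen surjection comes from Skryabin [Sk2].

**Lemma 3.1.** *Let $\mu\colon X\otimes V\to Y$ be a morphism of finite-dimensional comodules, and let $\theta>0$ be rational. For a subspace $U\subseteq X$ put*
$$\delta(U)=\theta\dim U-\dim\mu(U\otimes V).$$
*Let $X_0$ have least dimension among the subspaces maximizing $\delta$. Then $X_0$ is a subcomodule. The same holds for a morphism $V\otimes X\to Y$.*

*Proof.* The last sentence follows from the rest by passing to $H^{\mathrm{op}}$. Put $Y_0=\mu(X_0\otimes V)$ and $\mu_v=\mu(-\otimes v)$.

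*Step 1: a linear map that detects $X_0$.* Write $\theta=p/q$ with $p,q$ positive integers. Let $\mathcal S\subseteq\operatorname{Hom}(X^p,Y^q)$ consist of the matrices whose entries have the form $\mu_v$. If the coordinates of a subspace $U'\subseteq X^p$ span $U$, then $U'\subseteq U^p$ and $\mathcal SU'=\mu(U\otimes V)^q$. So $c=q\,\delta(X_0)$.

The rank theorem gives integers $m,n$ with $m/n=\theta$ and a matrix $g\colon X^m\to Y^n$, with entries of the form $\mu_v$, such that
$$\dim\ker g=n\,\delta(X_0)=m\dim X_0-n\dim Y_0 .$$
Since $g(X_0^m)\subseteq Y_0^n$, this forces $g(X_0^m)=Y_0^n$. A complement $E$ of $\operatorname{im}g$ in $Y^n$ has
$$\dim E=n\dim(Y/Y_0)-m\dim(X/X_0). \tag{3.2}$$

*Step 2: twisting by the coaction.* Let $\gamma_X$ be the automorphism $\xi\otimes h\mapsto\xi_0\otimes\xi_1h$ of the right $H$-module $X\otimes H$. Its inverse is $\xi\otimes h\mapsto\xi_0\otimes S(\xi_1)h$. Define $\gamma_Y$ in the same way, and put
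$$P=\gamma_X(X_0\otimes H),\qquad P'=\gamma_Y(Y_0\otimes H).$$
Colinearity of $\mu$ gives
$$\mu(\xi_0\otimes v)\otimes\xi_1h=\gamma_Y\big(\mu(\xi\otimes v_0)\otimes S(v_1)h\big).$$
Hence $(\mu_v\otimes\mathrm{id})P\subseteq P'$.

So $g$ and the inclusion of $E$ induce a surjection
$$\big((X\otimes H)/P\big)^m\oplus(E\otimes H)\longrightarrow\big((Y\otimes H)/P'\big)^n .$$
By (3.2), both sides are free right $H$-modules of the same finite rank. By weak finiteness the map is injective. Therefore
$$(g\otimes\mathrm{id})^{-1}\big((P')^n\big)=P^m. \tag{3.3}$$

*Step 3: minimality.* Put
$$X_1=\{\xi\in X:\xi\otimes1\in P\},\qquad Y_1=\{\zeta\in Y:\zeta\otimes1\in P'\}.$$
Applying $\mathrm{id}\otimes\varepsilon$ shows that $X_1\subseteq X_0$ and $Y_1\subseteq Y_0$. Step 2 gives $\mu(X_1\otimes V)\subseteq Y_1$, and (3.3) gives $g^{-1}(Y_1^n)=X_1^m$.

Since $Y_1^n\subseteq\operatorname{im}g$, we get
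$$m\dim X_1=\dim\ker g+n\dim Y_1 .$$
Thus $\delta(X_1)\ge\delta(X_0)$, and so $X_1=X_0$. This says that $\xi_0\otimes S(\xi_1)\in X_0\otimes H$ for all $\xi\in X_0$. As $S$ is bijective, $X_0$ is a subcomodule. ∎

Let $A\subseteq H$ be a coideal subalgebra and $A^+=A\cap\ker\varepsilon$. A *Hopf module* is a right $A$-module and $H$-comodule $M$ whose action map $M\otimes A\to M$ is colinear. Put $\overline M=M/MA^+$.

**Proposition 3.2.** *Let $V$ be a finite-dimensional subcomodule of a Hopf module $M$, and let $r$ be the dimension of its image in $\overline M$. Then*
$$\dim VF\ge r\dim F$$
*for every finite-dimensional subspace $F\subseteq A$.*

*Proof.* We may assume $r>0$. Choose a finite-dimensional coideal $X$ with $F\subseteq X\subseteq A$. Apply Lemma 3.1 to $V\otimes X\to VX$ with $\theta=r$.

If $\delta(F)>0$, then $X_0$ is a nonzero coideal. By (3.1), $X_0^+=X_0\cap A^+$ has codimension one in $X_0$. In $\overline M$, the image of $VX_0$ has dimension $r$, while the image of $VX_0^+$ is zero. Hence
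$$\dim VX_0^+\le\dim VX_0-r .$$
So $\delta(X_0^+)\ge\delta(X_0)$, contradicting the minimality of $X_0$. ∎

The next inequalities are uncertainty principles; compare [Ko].

**Proposition 3.3.** *Let $V,F$ be nonzero finite-dimensional coideals of $H$, and let $Z\subseteq V^n$ and $Z'\subseteq F^n$ be subspaces.*

1. *We have $\displaystyle\frac{\dim ZF}{\dim F}\ge\frac{\dim Z}{\dim V}$.*
2. *If $\sum_jz_jz'_j=0$ for all $z\in Z$ and $z'\in Z'$, then $\displaystyle\frac{\dim Z}{\dim V}+\frac{\dim Z'}{\dim F}\le n$.*

*Proof.* First let $n=1$. In both parts we apply Lemma 3.1 to subspaces of $V$, with $\theta=\dim F/\dim V$. By that lemma, if $\delta\le0$ on subcomodules, then $\delta\le0$ on all subspaces.

For (1), use the multiplication $V\otimes F\to VF$. A nonzero coideal $U\subseteq V$ has $\dim UF\ge\dim F$, by Proposition 3.2 with $M=A=H$. Hence $\delta(U)\le0$. So $\delta(Z)\le0$, which is (1).

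For (2), put $Y=VF$. Give dual spaces the comodule structure for which evaluation $Y^*\otimes Y\to k$ and coevaluation $k\to F\otimes F^*$ are colinear. Then
$$\nu\colon Y^*\otimes V\to F^*,\qquad\nu(\lambda\otimes v)(f)=\lambda(vf),$$
is colinear, being a composite of coevaluation, multiplication and evaluation. For $U\subseteq V$ we have
$$\dim\nu(Y^*\otimes U)=\dim F-\dim\{f\in F:Uf=0\}.$$
If $U$ is a nonzero coideal, this equals $\dim F$ by (3.1), so $\delta(U)\le0$. Hence $\delta(Z)\le0$, which gives $\theta\dim Z\le\dim F-\dim Z'$. This is (2).

For general $n$, let $Z_{(j)}\subseteq V$ consist of the $j$-th coordinates of the elements of $Z$ that vanish before position $j$. Then $\dim Z=\sum_j\dim Z_{(j)}$ and $Z_{(j)}F\subseteq(ZF)_{(j)}$. Summing over $j$ gives (1).

Define $Z'_{[j]}$ in the same way, using the elements of $Z'$ that vanish after position $j$. Then $Z_{(j)}Z'_{[j]}=0$, and summing gives (2). ∎

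## 4. Proof of Theorem B

### Part (1)

By passing to $H^{\mathrm{op}}$ if necessary, assume that $A$ is left amenable. We claim that
$$\operatorname{Tor}_1^A(M,k)=0\quad\text{for every Hopf module }M. \tag{4.1}$$

Tor commutes with directed unions, so we may assume $M=VA$ for a finite-dimensional subcomodule $V$. Make the free module $V\otimes A$ a Hopf module by the tensor product coaction. Let $N$ be the kernel of the morphism $V\otimes A\to M$. There is an exact sequence
$$0\to\operatorname{Tor}_1^A(M,k)\to\overline N\to V\to\overline M\to0. \tag{4.2}$$

Let $W\subseteq N$ be a finite-dimensional subcomodule, with image of dimension $t$ in $\overline N$. Choose a finite-dimensional $C\subseteq A$ with $1\in C$ and $W\subseteq V\otimes C$. For any finite-dimensional $F\subseteq A$, the map $V\otimes CF\to M$ kills $WF$, and its image contains $VF$. Applying Proposition 3.2 to $N$ and to $M$ gives
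$$\dim V\cdot\dim CF\ \ge\ \dim WF+\dim VF\ \ge\ (t+\dim\overline M)\dim F .$$

By amenability, $t+\dim\overline M\le\dim V$. As $W$ was arbitrary, $\dim\overline N+\dim\overline M\le\dim V$. Together with (4.2), this proves (4.1). In particular, $M\mapsto\overline M$ is exact on Hopf modules.

For a right $A$-module $U$, make $U\otimes H$ a Hopf module with coaction $\mathrm{id}\otimes\Delta$ and action
$$(u\otimes h)a=ua_1\otimes ha_2 .$$
The map $u\otimes h\mapsto u\otimes S(h)$ induces a natural isomorphism
$$\overline{U\otimes H}\cong U\otimes_AH .$$
Its inverse is induced by $\mathrm{id}\otimes S^{-1}$. This inverse is well defined because $ua\otimes h=(u\otimes hS^{-1}(a_2))a_1$ has the same class as $u\otimes hS^{-1}(a)$.

So $-\otimes_AH$ is a composite of exact functors, and $H$ is left flat. ∎

### Part (2)

The antipode of a weakly finite Hopf algebra is injective [Sk1, Theorem A(i)]. Hence $H$ embeds in
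$$\widetilde H=\varinjlim\big(H\xrightarrow{S^2}H\xrightarrow{S^2}\cdots\big),$$
which is weakly finite and has bijective antipode.

By passing to $H^{\mathrm{op,cop}}$ if necessary, assume that $K$ is left amenable. We use Hopf modules for $K\subseteq\widetilde H$. By the proof of part (1), $M\mapsto\overline M$ is exact.

*Step 1: $\overline M=0$ implies $M=0$.* Suppose $X\subseteq M$ is a nonzero finite-dimensional subcomodule. Since $S$ is bijective on $\widetilde H$, the dual space of $X$ has a comodule structure ${}^*\!X$ for which $k\to{}^*\!X\otimes X$ is colinear.

So the Hopf module ${}^*\!X\otimes M$ has a nonzero coinvariant element. This element defines a nonzero morphism $K\to{}^*\!X\otimes M$. Its kernel is a proper right ideal of $K$ that is also a coideal. Such an ideal is zero, by the identities $a_1S(a_2)=\varepsilon(a)1$ and $a=\varepsilon(a_1)a_2$.

By exactness, $k=\overline K$ embeds in ${}^*\!X\otimes\overline M$. So $\overline M\ne0$.

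*Step 2: the antipode of $K$ is bijective.* Put $K'=S^{-1}(K)\supseteq K$. For $a\in K$,
$$S^{-1}(a)-\varepsilon(a)1=-S^{-1}(a_2)\big(a_1-\varepsilon(a_1)1\big)\in K'K^+ .$$
So $\overline{K'/K}=0$, and $K'=K$ by Step 1.

Thus $S$ is an anti-automorphism of $K$. Hence $K$ is also right amenable, and $\widetilde H$ is right flat over $K$ by part (1).

*Step 3: Hopf modules are flat.* With the diagonal action, $M\otimes K$ is a free $K$-module. The flat module $\widetilde H_K$ is a filtered colimit of free modules. So $M\otimes\widetilde H$ is flat for the diagonal action.

The map $m\otimes h\mapsto m_0\otimes hm_1$ is an isomorphism onto this module from $M\otimes\widetilde H$ with $K$ acting on $M$ alone. Its inverse is $m\otimes h\mapsto m_0\otimes hS^{-1}(m_1)$. Hence $M$ is flat.

*Step 4: Hopf modules are projective.* Let $M=VK$ with $V$ a finite-dimensional subcomodule, and let $N$ be as in (4.2). Then $\overline N$ is finite-dimensional. Choose a finite-dimensional subcomodule $W\subseteq N$ that maps onto $\overline N$. By Step 1, $N=WK$. So $M$ is finitely presented and flat, hence projective.

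An arbitrary Hopf module is the union of a continuous well-ordered chain of Hopf submodules whose successive quotients have this form. It is therefore projective.

In particular $H/K$ is projective. So $H\cong K\oplus H/K$ is a projective generator as a right $K$-module. Since $K$ is amenable on both sides, the same argument in $H^{\mathrm{op,cop}}$ gives the left-hand statement. ∎

## 5. Proof of Theorem C

Replacing $H$ by $\widetilde H$, we may assume that the antipode is bijective.

### 5.1 An additive dimension

For a subspace $Z\subseteq A^n$, define
$$d(Z)=\sup_V\frac{\dim(Z\cap V^n)}{\dim V},$$
where $V$ runs over the nonzero finite-dimensional coideals contained in $A$. This definition does not involve the multiplication. Clearly $d(Z)>0$ whenever $Z\ne0$.

We compare $d$ with the dimension computed along Følner subspaces, as in Elek [El]. These subspaces can be taken to be coideals; compare [Am] for the cocommutative case.

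Indeed, let $C\ni1$ be a finite-dimensional coideal in $A$, and suppose $\dim CF<(1+\eta)\dim F$ with $\eta$ rational. Choose a finite-dimensional coideal $X$ with $F\subseteq X\subseteq A$. Lemma 3.1, applied to $C\otimes X\to CX$ with $\theta=1+\eta$, gives a coideal satisfying the same inequality as $F$.

So there is a net of nonzero finite-dimensional coideals $F_i\subseteq A$ such that $\dim CF_i/\dim F_i\to1$ for every finite-dimensional $C\subseteq A$ containing $1$. For a finite-dimensional subspace $M_0$ of any right $A$-module,
$$0\le\dim M_0CF_i-\dim M_0F_i\le\dim M_0\cdot\dim(CF_i/F_i)=o(\dim F_i). \tag{5.1}$$

**Lemma 5.1.** *Let $Z\subseteq A^n$ be a right submodule, generated by a finite-dimensional subspace $Z_0$. Then*
$$d(Z)=\lim_i\frac{\dim Z_0F_i}{\dim F_i}=\lim_i\frac{\dim(Z\cap F_i^n)}{\dim F_i}.$$

*Proof.* For each $V$ there is a finite-dimensional $C\ni1$ with $Z\cap V^n\subseteq Z_0C$. Proposition 3.3(1) and (5.1) therefore give
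$$\liminf_i\frac{\dim Z_0F_i}{\dim F_i}\ge d(Z).$$

Conversely, choose $C\ni1$ with $Z_0\subseteq C^n$. Then $Z_0F_i\subseteq Z\cap(CF_i)^n$, so
$$\dim Z_0F_i\le\dim(Z\cap F_i^n)+o(\dim F_i)\le\big(d(Z)+o(1)\big)\dim F_i .\qquad∎$$

For a finitely generated right module $M=M_0A$, with $M_0$ finite-dimensional, put
$$d_r(M)=\lim_i\frac{\dim M_0F_i}{\dim F_i}.$$
If $M=A^n/Z$, this limit exists and equals $n-d(Z)$, by Lemma 5.1. By (5.1) it is independent of $M_0$. On submodules of $A^n$ it agrees with $d$.

**Lemma 5.2.** *The function $d_r$ is additive on short exact sequences.*

*Proof.* It suffices to show that $d_r(Z'/Z)=d(Z')-d(Z)$ for submodules $Z\subseteq Z'\subseteq A^n$. Let $Z'_0\subseteq C^n$ generate $Z'$, with $C\ni 1$ finite-dimensional.

By Lemma 5.1, $Z_0'F_i$ has codimension $o(\dim F_i)$ in $Z'\cap(CF_i)^n$. Intersecting with $Z$ gives
$$\dim(Z_0'F_i\cap Z)=\big(d(Z)+o(1)\big)\dim F_i .$$
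So the image of $Z_0'F_i$ in $Z'/Z$ has dimension $\big(d(Z')-d(Z)+o(1)\big)\dim F_i$. ∎

The same construction in $H^{\mathrm{op}}$ gives an additive function $d_l$ on finitely generated left modules. It also agrees with $d$ on submodules of $A^n$. Consequently
$$d_l(I/I')=d(I)-d(I')=d_r(I/I')\qquad\text{for two-sided ideals }I'\subseteq I. \tag{5.2}$$

**Lemma 5.3.** *For an $n\times m$ matrix $\alpha$ over $A$, we have $d_r(\alpha A^m)=d_l(A^n\alpha)$.*

*Proof.* Call these numbers $r$ and $l$. By additivity, the rows killed by $\alpha$ have $d=n-l$, and the columns killed by $\alpha$ have $d=m-r$.

The former are orthogonal to $\alpha A^m$, and the latter are orthogonal to $A^n\alpha$. Taking suprema in Proposition 3.3(2) gives
$$(n-l)+r\le n,\qquad l+(m-r)\le m .$$
So $r=l$. ∎

We write $\operatorname{rk}\alpha$ for this common value.

### 5.2 The ring of fractions is artinian

Let $N$ be the prime radical of $A$. Small's theorem [MR, §4.1] says that a noetherian ring has an artinian classical ring of fractions if every element that is regular modulo $N$ is regular. We verify this condition using an affiliated series.

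Construct ideals $0=I_0\subset I_1\subset\dots\subset I_t=A$ as follows. Let $P_j$ be maximal among the annihilators of nonzero left submodules of $A/I_{j-1}$. It is a prime ideal. Put
$$I_j=\{a\in A:P_ja\subseteq I_{j-1}\}.$$

The left $A/P_j$-module $I_j/I_{j-1}$ is torsion-free. Indeed, its torsion submodule is a sub-bimodule and is finitely generated on the right. It is therefore killed by a single regular element of $A/P_j$, and so it vanishes by the maximality of $P_j$.

Left multiplication by generators of the left ideal $P_j$ embeds the right module $A/I_j$ in a finite direct sum of copies of $A/I_{j-1}$. By induction, each $I_j/I_{j-1}$ embeds in a finitely generated free right module. So $d_r(I_j/I_{j-1})>0$. By (5.2), $d_l(I_j/I_{j-1})>0$. Since $I_j/I_{j-1}$ is a finitely generated left $A/P_j$-module,
$$d_l(A/P_j)>0. \tag{5.3}$$

If $P'\subsetneq P$ are primes, then $P/P'$ contains a regular element of $A/P'$, and additivity gives $d_l(A/P)=0$. So every $P_j$ is a minimal prime. Every minimal prime occurs among the $P_j$, because $P_1\cdots P_t=0$.

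Let $c$ be regular modulo $N$. Then $c$ is regular modulo each $P_j$. So left multiplication by $c$ is injective on each $I_j/I_{j-1}$, and hence on $A$. By symmetry, so is right multiplication by $c$. Thus $A$ has an artinian classical ring of fractions $Q$.

### 5.3 The ring of fractions is self-injective

We first show that
$$d_l(M)=0\quad\Longrightarrow\quad Q\otimes_AM=0. \tag{5.4}$$

Let $U$ be a nonzero left ideal of $A/N$. It has nonzero image $U'$ in some $A/P_j$. The prime noetherian ring $A/P_j$ embeds in a finite direct sum of copies of $U'$. So $d_l(U)>0$, by (5.3).

Now let $J$ be the annihilator of an element of $M$. Then $d_l(A/(J+N))=0$. So no nonzero left ideal of $A/N$ embeds in $A/(J+N)$, and $(J+N)/N$ is essential in $A/N$. By Goldie's theorem, $J$ contains an element that is regular modulo $N$, and hence regular. This proves (5.4).

Let $M$ be a finitely generated right $A$-module, and choose an exact sequence
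$$A^p\xrightarrow{\ \beta\ }A^m\xrightarrow{\ \alpha\ }A^n\to M\to0 .$$
By additivity, $\operatorname{rk}\alpha+\operatorname{rk}\beta=m$. We have
$$\operatorname{Ext}^1_A(M,A)=\{\lambda\in A^m:\lambda\beta=0\}\,/\,A^n\alpha .$$
By Lemma 5.3, this left module has
$$d_l=(m-\operatorname{rk}\beta)-\operatorname{rk}\alpha=0 .$$
Since $Q$ is flat over $A$ on both sides, (5.4) gives
$$\operatorname{Ext}^1_Q(M\otimes_AQ,\,Q)\cong Q\otimes_A\operatorname{Ext}^1_A(M,A)=0 .$$

Every finitely generated right $Q$-module has the form $M\otimes_AQ$. So the artinian ring $Q$ is self-injective, that is, quasi-Frobenius.

If $A$ has finite global dimension, then so does $Q$. A quasi-Frobenius ring of finite global dimension is semisimple, so $A$ is semiprime. ∎

## 6. Both hypotheses in Theorem B(1) are needed

**Weak finiteness cannot be dropped, even in GK-dimension 3.** In the Hopf algebra $L$, the third row of $u$ spans the coideal $kx+kyz+kz$. It generates a coideal subalgebra $A$ with basis
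$$1,\qquad x^m,\qquad z^m,\qquad x^iyz^m\qquad(i\ge0,\ m\ge1).$$
The left ideal $Az$ is spanned by the $z^m$ and by the $x^iyz^m$ with $m\ge2$. The left ideal $Ayz$ is spanned by the $x^iyz$. So $Az\cap Ayz=0$.

However, $0\ne yz\in Lz\cap Lyz$. Hence $L$ is not right flat over $A$, although $A$ has polynomial growth.

**Amenability cannot be dropped, even for noetherian $H$.** Let $\Gamma$ be a polycyclic group containing a free monoid of rank two, and let $A\subset k\Gamma$ be the algebra of that monoid. Then $A^2$ embeds in $A$ as a right module. If $k\Gamma$ were left flat over $A$, then $(k\Gamma)^2$ would embed in $k\Gamma$. This is impossible, because $k\Gamma$ is noetherian.
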